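\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}

\def\BF{\mathbb{F}}
\def\BP{\mathbb{P}}
\def\GG{\mathbf{G}}
\def\ZZ{\mathbf{Z}}
\def\fg{\mathfrak{g}}
\def\fz{\mathfrak{z}}
\def\ft{\mathfrak{t}}
\def\fm{\mathfrak{m}}
\def\CO{\mathcal{O}}

\begin{document}
\title[Growth with a unipotent generator]{Growth in finite simple groups of Lie type\\ with a unipotent generator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Let $L$ be a finite simple group of Lie type of rank $r$ over
  $\BF_{p^f}$, with $p\ge(2rf)^C$. We prove that every generating set
  of $L$ which contains an element of order $p$ gives a Cayley graph
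  of diameter at most $(\log|L|)^C$, where $C$ is an absolute
  constant. The Jordan type of this element and the other generators
  are arbitrary.
  \par
  The proof uses a growth theorem for the least degree of a
  hypersurface containing a set. Its exponent does not depend on the
  rank, and its constants are polynomial in the rank.
\end{abstract}

\section{Introduction}

Let $S$ be a symmetric generating set of a finite group $G$. We always
assume that $1\in S$, and write $S^k$ for the set of products of $k$
elements of $S$. The Cayley graph $\Gamma(G,S)$ joins $x$ to $sx$ for
$s\in S$, so its diameter is the least $k$ for which $S^k$ is all of
$G$. The central problem about these diameters appears in \cite{BS}.

\begin{conj}[Babai]
  There is an absolute constant $C$ such that
  $\diam\Gamma(L,S)\le(\log|L|)^C$ whenever $S$ generates a
  non-abelian finite simple group $L$.
\end{conj}

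Helfgott \cite{He} settled the case of $PSL(2,p)$. Pyber and Szab\'o
\cite{PS}, and independently Breuillard, Green and Tao \cite{BGT},
settled all groups of Lie type of bounded rank. For alternating groups,
the quasipolynomial bound of Helfgott and Seress \cite{HS} has recently
been made polynomial by Buci\'c, He and Ku\v{c}er\'ak \cite{BHK}.

This leaves the classical groups of large dimension $n$ over $\BF_q$.
Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ} bound their diameters by
$q^{O(n(\log n)^2)}$. For untwisted groups of large characteristic,
Bajpai, Dona and Helfgott \cite{BDH} give a power of $\log|L|$ whose
exponent is polynomial in $n$. An absolute exponent is known for random
generators \cite{EJe} and for generating sets containing a transvection
\cite{Ha,GHS,Eb}. For $SL(n,q)$ it is known more generally when some
generator $g$ has bounded support \cite{Sup}, the support being the
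rank of $g-1$. These last results hold in small characteristic too, but
they all start from a generator that fixes nearly the whole space.

Our main result puts no bound on the support.

\begin{thm}\label{main}
  There is an absolute constant $C$ with the following property. Let
  $L$ be a finite simple group of Lie type of rank $r$ over
  $\BF_{p^f}$, where $p\ge(2rf)^C$. If a symmetric generating set $S$
  of $L$ contains an element of order $p$, then
  $$
  \diam\Gamma(L,S)\le(\log|L|)^C .
  $$
\end{thm}

For example, if $p\ge n^C$ then Babai's bound holds for $PSL(n,p)$ with
respect to any generating set that contains a single Jordan block of
size $n$. We do not prove the full conjecture. Our argument uses both
the special generator and the lower bound on $p$ in an essential way.

\section{Results on growth}

We use the following consequence of the product theorem.

\begin{thm}[\cite{PS,BGT}]\label{bounded}
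  If $H$ is $SL(2,q)$ with $q\ge5$, or a finite simple group of Lie
  type of bounded rank, then every connected Cayley graph of $H$ has
  diameter at most $(\log|H|)^{O(1)}$.
\end{thm}

We may therefore assume that $L=G/Z(G)$, where $G$ is one of $SL(n,q)$,
$SU(n,q)$, $Sp(n,q)$, $\Omega^{\epsilon}(n,q)$, with $q=p^f$ and $n$
larger than a suitable absolute constant. Let $F$ be $\BF_{q^2}$ in the
unitary case and $\BF_q$ otherwise. Identify $F^n$ with $\BF_p^m$, so
that $m\le2nf$. Throughout we assume $p>m$, and $K$ denotes the
algebraic closure of $\BF_p$.

Being $F$-linear and preserving the form, if there is one, are
conditions given by equations of degree at most $2$ over $\BF_p$. Let
$\GG$ be the identity component of the subgroup of $GL(m,K)$ which they
define. It contains $G$, and it is a product of $f$ copies of
$GL(n,K)$, $Sp(n,K)$ or $SO(n,K)$, permuted cyclically by the Frobenius
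map. Put $N=\dim\GG\le m^2$. Let $\ZZ$ be the connected centre of
$\GG$, and let $\fg$ and $\fz$ be the Lie algebras of $\GG$ and $\ZZ$.

Let $R_t$ be the space of functions on $\GG$ given by polynomials of
degree at most $t$ in the matrix entries. We measure a set
$A\subset\GG$ by
$$
\omega(A)=\min\{t:\ \text{some non-zero element of $R_t$ vanishes on $A$}\}.
$$

\begin{thm}\label{growth}
  Let $A$ be a symmetric subset of $\GG$ which contains $1$ and is a
  finite union of cosets of $\ZZ$. Put $\omega=\omega(A)$. Then
  $$
  \omega(A^9)\ \ge\ m^{-C}\,\omega\cdot\min(\omega,\,p/\omega)^{1/10},
  $$
  where $C$ is an absolute constant.
\end{thm}

The term $p/\omega$ cannot be dropped, since $\GG(\BF_p)$ is a
subgroup. Because the loss $m^{-C}$ is only polynomial, growth begins
as soon as $\omega$ exceeds a fixed power of $m$. This leads to the
following criterion, which will imply Theorem~\ref{main}.

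\begin{thm}\label{criterion}
  There are absolute constants $C_1,C_2$ with the following property.
  Let $p\ge m^{C_2}$ and let $S$ be a symmetric generating set of $G$.
  Let $\varphi$ be a polynomial map of degree at most $m$ from $K^d$,
  $d\ge1$, to the space of $m\times m$ matrices. Suppose that the
  image of $\varphi$ contains more than $m^{C_1d}$ elements of $S^\ell$
  which are distinct modulo $Z(G)$. Then
  $$
  \diam\Gamma(G,S)\le\ell\,(\log|G|)^{C_2}.
  $$
\end{thm}

Linear maps $\varphi$ already give further cases of Babai's conjecture.
Let $p$ exceed a large enough power of $m$.
\begin{enumerate}[a)]
\item Suppose that $S$ contains a maximal torus of $G$. The torus spans
  a space of dimension at most $m$, and has at least $p^{m/10}$
  elements modulo the centre. Hence the diameter is at most
  $(\log|G|)^{C_2}$.
\item Suppose that some $g\in S$ has minimal polynomial of degree $d$
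  over $\BF_p$, and order greater than $m^{C_1d}$ modulo the centre.
  The powers of $g$ span a space of dimension $d$. Hence the diameter
  is at most $m^{O(d)}(\log|G|)^{C_2}$, which is Babai's bound for
  bounded $d$.
\end{enumerate}

\section{A corollary on expansion}

In bounded rank, growth leads to expander families for many generating
sets \cite{BG}, and over $\BF_p$ to uniform expansion for almost all
primes \cite{BB}. Our estimate is weaker, but it is uniform in the rank
and holds for every prime in the range of Theorem~\ref{main}.

\begin{cor}
  In the situation of Theorem~\ref{main}, every $B\subset L$ with
  $|B|\le|L|/2$ satisfies $|SB\setminus B|\ge|B|/(2(\log|L|)^C)$.
\end{cor}

\begin{proof}
  By averaging, $|gB\setminus B|\ge|B|/2$ for some $g\in L$. This
  quantity is subadditive in $g$, and $g$ is a product of at most
  $(\log|L|)^C$ elements of $S$.
\end{proof}

\section{Methods}

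The argument of \cite{PS,BGT} gains from maximal tori. Their dimension
is a fraction of about $1/n$ of the dimension of the group, and the
growth exponent reflects this. We use neither tori nor counting to
obtain growth. The proof has three stages.

First, the powers of a unipotent element lie on a curve of degree less
than $m$. So a polynomial of small degree which vanishes on a short
ball must vanish on this curve. Multiplying conjugates of the curve, we
find that $\omega$ is a large power of $m$ on a ball of polynomial
radius (Section~\ref{start}). The passage from unipotent elements to
curves goes back to Nori \cite{No}.

Next, $O(\log\log p)$ applications of Theorem~\ref{growth} produce a set
of size at least $|G|^{1-\varepsilon}$. That theorem is a kind of
incidence bound between points $(h,z)$ and ``lines'' $z=ahbhc$ in
$\GG\times\GG$, in the spirit of Elekes's approach to sums and products
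\cite{El}. It is inspired by Lewko's discovery \cite{Le} that the
polynomial method gives the Szemer\'edi--Trotter bound in positive
characteristic. We build an auxiliary polynomial with many zeros of
high order (Section~\ref{degree}), and rule it out by a zero estimate
(Section~\ref{zero}). This estimate follows the method of Philippon
\cite{Ph} and of Faltings's product theorem \cite{Fa}, with an extra
argument for inseparability.

Finally, a bounded power of such a large set contains elements of small
support. For $SL(n,q)$ a much stronger statement is due to Evra,
Kindler and Lifshitz \cite{EKL}; a direct argument is enough here. We
obtain a long root subgroup, and finish with the angle method of Dymara
and Januszkiewicz \cite{DJ} and of Ershov and Jaikin-Zapirain
\cite{EJ} (Section~\ref{large}).

We need three standard facts, all valid over $K$.
\begin{enumerate}[(F1)]
\item The common zero set in $K^d$ of any family of polynomials of
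  degree at most $t$, where $t\ge1$, has at most $t^d$ irreducible
  components. This is B\'ezout's inequality \cite{Fu}.
\item On an irreducible variety $V\subset K^\nu$ of dimension $u$, the
  polynomials of degree at most $t$ give a space of functions of
  dimension at most $\deg(V)\binom{t+u}{u}$ \cite{Ch}.
\item Suppose that no non-zero polynomial of degree less than $t$
  vanishes on $Y\subset K^\nu$, where $t>0$. Then a non-zero polynomial
  of degree $D$ vanishes to order less than $\nu(D/t+1)$ at some point
  of $Y$.
\end{enumerate}
For (F3) we may assume that $Y$ is finite. Its homogeneous ideal $I$
satisfies $I^{(\nu s)}\subset I^s$ by the theorem of Hochster and Huneke
\cite{HH}, and $I^s$ contains no non-zero form of degree less than $st$.

\section{A zero estimate}\label{zero}

\begin{prop}\label{zeroest}
  Let $g(x,y)$ be a non-zero polynomial on $K^\nu\times K^\nu$, of
  degree at most $\Lambda k$ in $x$ and at most $\Lambda$ in $y$, where
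  $\Lambda,k$ are positive integers. Put $\Theta=8\nu^2\Lambda$ and
  assume that
  $$
  \Theta^{10}\le\min(k,\,p/k).
  $$
  Let $Y$ be the set of those $y$ for which $g(\cdot,y)$ vanishes to
  order at least $k$ at $y$. Then some non-zero polynomial of degree at
  most $(2\nu+1)^6\sqrt k$ vanishes on $Y$.
\end{prop}

\begin{proof}
  Put $\kappa=\lfloor k/(2\nu+1)\rfloor$, so $k/(4\nu)\le\kappa<k<p$.
  For $1\le i\le2\nu+1$ let $I_i$ be the ideal generated by the
  derivatives $\partial_x^\alpha g$ with $|\alpha|<i\kappa$, and let
  $Z_i$ be its zero set. These sets decrease, and $\dim Z_1<2\nu$. If
  $y\in Y$ then $(y,y)\in Z_{2\nu+1}$. Choose a nested chain of
  irreducible components of the $Z_i$ through $(y,y)$. Two consecutive
  members have the same dimension. Hence $(y,y)$ lies on a common
  component $V$ of $Z_i$ and $Z_{i+1}$ for some $i$.

  Consider any such common component $V$, and let $c\ge1$ be its
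  codimension. Let $V_1,V_2\subset K^\nu$ be the closures of its
  projections to the $x$- and $y$-spaces, of codimensions $c_1,c_2$.
  Then $c\ge c_1+c_2$. Write the generic rank of the differential of
  $V\to V_2$ as $\nu-c_2-s$, with $s\ge0$. At a general point of $V$
  the $x$-directions span a subspace of dimension
  $$
  \rho=c-c_2-s
  $$
  in the normal space. We call $(i,c,c_1,c_2,s)$ the type of $V$.

  \smallskip\noindent\emph{Multiplicity.}
  Let $(\CO,\fm)$ be the local ring of $K^{2\nu}$ at the generic point
  of $V$, and let $\lambda(V)$ be the length of $\CO/I_i\CO$. There are
  $\rho$ of the derivations $\partial/\partial x_a$, say
  $\partial_1,\dots,\partial_\rho$, and elements
  $u_1,\dots,u_\rho\in\fm$ with
  $\partial_au_b\equiv\delta_{ab}\pmod\fm$. Let $J_t$ be the ideal of
  those $u\in\CO$ for which $\partial^\alpha u\in\fm$ for all
  $\alpha\in\mathbb{N}^\rho$ with $|\alpha|<t$. Since
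  $V\subset Z_{i+1}$, we have $I_i\subset J_{\kappa+1}$. The quotient
  $J_t/J_{t+1}$ is a vector space over $\CO/\fm$. For $t\le\kappa<p$
  the monomials of degree $t$ in $u_1,\dots,u_\rho$ are independent in
  it, as one sees by applying the $\partial^\alpha$ with $|\alpha|=t$.
  Therefore
  \begin{equation}\label{length}
    \lambda(V)\ge\binom{\kappa+\rho}{\rho}\ge(4\nu^2)^{-c}\,k^{\rho}.
  \end{equation}

  \smallskip\noindent\emph{Degrees.}
  Take closures in $\BP^\nu\times\BP^\nu$, with hyperplane classes
  $\xi,\eta$, and write $[V]=\sum_e\delta_e(V)\,\xi^e\eta^{c-e}$.
  Summing over the components of one type, we have
  \begin{equation}\label{bezout}
    \sum_V\lambda(V)\,\delta_e(V)\le\binom ce(\Lambda k)^e\Lambda^{c-e}
    \le(2\Lambda)^ck^e .
  \end{equation}
  This is the usual multiprojective B\'ezout inequality. Indeed, the
  generators of $I_i$ span a linear system of bidegree
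  $(\Lambda k,\Lambda)$. Intersect successively with $c$ general
  members of it. After each of the first $c-1$ steps discard the
  components inside the base locus; none of them contains any $V$. The
  resulting cycle contains $V$ with multiplicity at least $\lambda(V)$,
  and discarding effective cycles cannot increase the numbers
  $\delta_e$.

  The number $\delta_{c_1}(V)$ is the product of $\deg V_1$ and the
  degree of the generic fibre of $V\to V_1$. Similarly,
  $\delta_{c-c_2}(V)$ is the product of $\deg V_2$ and the degree of
  the generic fibre of $V\to V_2$. We claim that this last degree is at
  least $p^s$. Let $u$ be the dimension of the fibre. By a general
  linear projection, its degree equals $[E:E_0]$, where $E=K(V)$ and
  $E_0$ is generated over $K(V_2)$ by $u$ elements. Since
  $\dim\Omega_{E/K(V_2)}=u+s$, we have $\dim\Omega_{E/E_0}\ge s$. Thus
  $[E:E_0]\ge[E:E_0E^p]\ge p^s$, as claimed.

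  Now \eqref{length} and \eqref{bezout}, with $e=c-c_2=\rho+s$ and with
  $e=c_1$, give
  $$
  (p/k)^{s}\sum_V\deg V_2\le\Theta^c,
  \qquad
  k^{\,c-c_1-c_2-s}\sum_V\deg V_1\le\Theta^c .
  $$

  \smallskip\noindent\emph{Conclusion.}
  The first inequality gives $s\le c/10$. The second then gives
  $c_1+c_2\ge4c/5$. Moreover, as $c\ge c_1+c_2$, both sums are at most
  $\Theta^ck^s\le k^{c/5}$. Choose $a\in\{1,2\}$ with $c_a\ge2c/5$.
  The varieties $V_a$ have codimension $c_a\ge1$ and total degree at
  most $k^{c_a/2}$. For $t=\lceil\nu\sqrt k\rceil$ we have
  $$
  \binom{t+\nu}{\nu}\Big/\binom{t+\nu-c_a}{\nu-c_a}
  \ge(1+t/\nu)^{c_a}>k^{c_a/2}.
  $$
  By (F2), a non-zero polynomial of degree at most $t$ vanishes on all
  the $V_a$. It vanishes at every $y$ for which $(y,y)$ lies on a
  component of the given type. There are at most $(2\nu+1)^5$ types,
  and we take the product of these polynomials.
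\end{proof}

\section{Growth of the degree}\label{degree}

In this section we prove Theorem~\ref{growth}. We write $X\lesssim Y$
if $X\le m^CY$ for an absolute constant $C$. Put $D=\omega(A^9)$, so
$D\ge\omega$. We may assume that $\omega$ exceeds a large fixed power
of $m$, since otherwise there is nothing to prove.

\subsection*{The auxiliary function}
We first note that
\begin{equation}\label{hilbert}
  \dim R_{t-u}\ge(1-2m^2u/t)\dim R_t\qquad(0\le u\le t/2).
\end{equation}
Indeed, $\dim R_t$ counts the standard monomials of degree $t$ of a
homogeneous ideal in $m^2+1$ variables, and standard monomials are
closed under division. Join such a monomial $\mu$ of degree $t$ to
$\mu/x_i$ with weight equal to the exponent of $x_i$ in $\mu$. Double
counting gives $t\dim R_t\le(t+m^2)\dim R_{t-1}$, which implies
\eqref{hilbert}.

Let $P\in R_D$ be non-zero and vanish on $A^9$. Put $w=\omega-1$.
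Choose $H\subset A$ with $|H|=\dim R_w$ such that no non-zero element
of $R_w$ vanishes on $H$. Set
$$
e=w-\Big\lfloor\frac w{4m^2}\Big\rfloor,\qquad
k=\Big\lfloor\frac w{8m^3}\Big\rfloor,\qquad E=20m^2D .
$$
We look for a function $Q(a,b,c,h)$ in $R_E^{\otimes3}\otimes R_e$ such
that
$$
Q(a,b,c,h)\in P(ahbhc)\cdot R_{E-D}^{\otimes3}
\qquad\text{for each fixed }h\in H .
$$
By \eqref{hilbert} there are at least $\frac12|H|(\dim R_E)^3$ unknowns.
Multiplication by $P(ahbhc)$ is injective, so there are at most
$(1-0.9^3)|H|(\dim R_E)^3$ linear conditions. Hence a non-zero solution
$Q$ exists. Define the non-zero regular function
$$
\Phi(a,b;h,z)=Q\big(a,b,(ahbh)^{-1}z,h\big)
$$
on $\GG^4$. For $h\in H$ and $z\in A^9$ it vanishes identically in
$a,b$.

\begin{lem}\label{order}
  Let $a_0,b_0\in A$ and $c_0\in A^5$. For every $h\in\GG$ the function
  $(a,b)\mapsto\Phi(a,b;h,a_0hb_0hc_0)$ vanishes to order at least $k$
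  at $(a_0,b_0)$.
\end{lem}

\begin{proof}
  Let $(\CO,\fm)$ be the local ring of $\GG^2$ at $(a_0,b_0)$. Write
  $a^{-1}a_0=1+\alpha$ and $b^{-1}b_0=1+\beta$, so that the entries of
  $\alpha$ and $\beta$ lie in $\fm$. Our function is $Q(a,b,c,h)$, where
  $$
  c=\big(1+h^{-1}\beta h\big)\big(1+(hb_0h)^{-1}\alpha\,hb_0h\big)\,c_0 .
  $$
  After multiplication by $(\det h)^2$, the entries of these two
  conjugates are polynomials in $h$ of degree at most $2m$, with
  coefficients in $\fm$. Thus modulo $\fm^k$ the function
  $(\det h)^{2k}Q(a,b,c,h)$ is a polynomial in $h$ of degree at most
  $e+2mk\le w$, with coefficients in $\CO/\fm^k$. It vanishes for
  $h\in H$, because then $a_0hb_0hc_0\in A^9$. By the choice of $H$ it
  vanishes for all $h\in\GG$.
\end{proof}

\subsection*{Coordinates}
The Cayley map $\psi(x)=(1-x)(1+x)^{-1}$ is an isomorphism from
$\{x\in\fg:\det(1-x^2)\ne0\}$ onto $\{g\in\GG:\det(1+g)\ne0\}$. Its
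inverse is given by the same formula. It commutes with conjugation and
maps central elements into $\ZZ$. Put $X=\psi^{-1}(A)$.

If a non-zero polynomial $T$ of degree $t$ on $\fg$ vanishes on $X$,
then $\det(1+g)^{t+1}T(\psi(g))$ is a non-zero element of $R_{m(t+1)}$
which vanishes on $A$. So $t\ge\omega/(2m)$. Considering one variable
at a time, we get
\begin{equation}\label{dense}
  \text{a non-zero polynomial vanishing on $X\times X$ has degree }
  \ge\omega/(2m).
\end{equation}

Write all four arguments of $\Phi$ in Cayley coordinates, and clear the
denominators using powers of the determinants $\det(1\pm\,\cdot\,)$.
This gives a non-zero polynomial $\Psi$ of degree $\lesssim D$. Let
$x\in\fg^2$ denote the coordinates of $(a,b)$, and regard $\Psi$ as a
function of $(h,z)$ with values in $K[x]$. Apply (F3) and \eqref{dense}
to one of its non-zero coefficients. We find a point
$(h_1,z_1)\in A\times A$ of the chart at which $\Psi$ vanishes to some
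order
$$
j\lesssim D/\omega .
$$
Use local coordinates $h=\psi(\eta)h_1$ and $z=\psi(\zeta)z_1$, and let
$\Psi_j(x;\eta,\zeta)\ne0$ be the term of degree $j$ in $(\eta,\zeta)$.
Its degree in $x$ is $\lesssim D$.

\subsection*{The lines through a point}
Let $x_0\in X\times X$ correspond to $(a_0,b_0)$. Put
$c_0=(a_0h_1b_0h_1)^{-1}z_1\in A^5$. For $\eta\in\fg$ and $\tau\in\fz$
consider the curve
$$
h=\psi(t\eta)h_1,\qquad z=a_0hb_0hc_0\,\psi(t\tau),\qquad t\in K .
$$
At $t=0$ it passes through $(h_1,z_1)$, and along it
$$
\zeta=t\big(\Ad(a_0)\eta+\Ad(a_0h_1b_0)\eta+\tau\big)+O(t^2).
$$
Since $A^5\ZZ=A^5$, Lemma~\ref{order} applies at every point of the
curve. Taking the coefficient of $t^j$, we see that
\begin{equation}\label{leading}
  x\longmapsto\Psi_j\big(x;\ \eta,\ \Ad(a_0)\eta+\Ad(a_0h_1b_0)\eta+\tau\big)
\end{equation}
vanishes to order at least $k$ at $x_0$.

We claim that the following map $\GG^2\times\fg\times\fz\to\fg^2$ is
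dominant:
$$
(a,b,\eta,\tau)\longmapsto\big(\eta,\ \Ad(a)\eta+\Ad(ah_1b)\eta+\tau\big).
$$
Let $\eta$ be regular semisimple. Then $\eta_1=\Ad(a)\eta$ and
$\eta_2=\Ad(ah_1b)\eta$ are arbitrary conjugates of $\eta$, and it is
enough to arrange that $[\fg,\eta_1]+[\fg,\eta_2]+\fz=\fg$. As $p>m$,
the trace form is non-degenerate on $\fg$ and on $\fz$. The orthogonal
complement of this sum is $\ft_1\cap\ft_2\cap\fz^\perp$, where $\ft_i$
is the Cartan subalgebra centralising $\eta_i$. Take
$\eta_2=\Ad(u)\eta_1$, where $u$ is a regular unipotent element of a
Borel subgroup whose Lie algebra contains $\ft_1$. An element of
$\ft_1\cap\ft_2$ is then fixed by $u$. So all simple roots vanish on
it, and it lies in $\fz$. This proves the claim.

Consequently we can fix $\eta$ and $\tau$ so that
$$
\Psi_j\big(x;\ \eta,\ \Ad(a)\eta+\Ad(ah_1b)\eta+\tau\big)
$$
is a non-zero function of $(x,a,b)$. Write $(a,b)$ in Cayley
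coordinates $y\in\fg^2$ and clear denominators. We obtain a non-zero
polynomial $g(x,y)$ of degree $\lesssim D$ in $x$ and $\lesssim j$ in
$y$. By \eqref{leading}, $g(\cdot,y)$ vanishes to order at least $k$ at
$y$ for every $y\in X\times X$.

As $\omega\lesssim k$, the degree conditions of
Proposition~\ref{zeroest} hold with $\nu=2N$ and some
$\Lambda\lesssim D/\omega$. Its conclusion would give a non-zero
polynomial of degree $\lesssim\sqrt\omega$ vanishing on $X\times X$.
This contradicts \eqref{dense}, because $\omega$ exceeds a large power
of $m$. So the remaining hypothesis of the proposition fails, and
$$
\min(\omega,p/\omega)^{1/10}\lesssim\min(k,p/k)^{1/10}
<8\nu^2\Lambda\lesssim D/\omega .
$$
This proves Theorem~\ref{growth}.\qed

\section{Starting the growth}\label{start}

\begin{prop}\label{begin}
  Let $S$ be a symmetric generating set of $G$, let $t\ge2$, and let
  $\varphi$ be a polynomial map on $K^d$ of degree at most $m$. If the
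  image of $\varphi$ contains more than $(tm)^d$ elements of $S$ which
  are distinct modulo $Z(G)$, then $\omega(\ZZ S^{N(N+1)})>t$.
\end{prop}

\begin{proof}
  For $B\subset\GG$ let $B^\sharp$ be the common zero set in $\GG$ of
  the elements of $R_t$ that vanish on $B$. The space $R_t$ is
  invariant under left and right translations, so
  $B_1^\sharp B_2^\sharp\subset(B_1B_2)^\sharp$. We must show that
  $(\ZZ S^{N(N+1)})^\sharp=\GG$.

  Compose $\varphi$ with all polynomials of degree at most $t$ on
  matrix space that vanish on $S$. By (F1), some irreducible component
  of the resulting zero set contains preimages of two elements of $S$
  which are distinct modulo $Z(G)$, hence modulo $\ZZ$. The invertible
  matrices in the image of this component form an irreducible set.
  This set satisfies the equations of degree at most $2$ used to define
  $\GG$, and it meets $\GG$, so it lies in $\GG$. Thus $S^\sharp$
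  contains an irreducible variety $W$ which lies in no coset of $\ZZ$.
  As $S\subset GL(m,p)$, it also contains the Frobenius images
  $W=W_0,W_1,\dots,W_{f-1}$ of $W$.

  For fixed $i$, consider the group generated by $\ZZ$ and the sets
  $xW_iW_i^{-1}x^{-1}$ with $x\in S^u$. It is closed and connected. As
  $u$ increases, its dimension increases until it is normalised by $S$.
  So for $u=N$ it is normalised by $G$, and its Lie algebra is a
  $G$-submodule of $\fg$ strictly containing $\fz$. Now
  $\fg=\fz\oplus\fg_0\oplus\dots\oplus\fg_{f-1}$, where the $\fg_a$ are
  the Frobenius twists of the adjoint module of a simple factor. For
  $p>m$ these are non-trivial, irreducible and pairwise non-isomorphic
  $G$-modules, by Steinberg's theorems. Hence the Lie algebra for $i=0$
  contains some $\fg_a$, and the one for general $i$ contains
  $\fg_{a+i}$, with indices modulo $f$. It follows that $\ZZ$ and the
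  sets $xW_iW_i^{-1}x^{-1}$, for $x\in S^N$ and all $i$, generate $\GG$.

  Let $Y=Y\ZZ$ be a closed irreducible proper subset of $\GG$. Then $Y$
  is not invariant under right multiplication by one of these sets. For
  that choice of $x$ and $i$, the translates $Yxw$ with $w\in W_i$ are
  not all equal. So the closure of $YxW_i$ has larger dimension than
  $Y$. If $Y\subset(\ZZ S^u)^\sharp$, this closure lies in
  $(\ZZ S^{u+N+1})^\sharp$. Starting from $Y=\ZZ$, we reach $\GG$ in at
  most $N$ steps.
\end{proof}

\section{Large sets}\label{large}

\begin{prop}\label{finish}
  Let $\varepsilon=10^{-4}$, and suppose that $p$ exceeds a large
  enough absolute power of $m$. If $A$ is a symmetric generating set of
  $G$ with $|A|\ge|G|^{1-\varepsilon}$, then
  $\diam\Gamma(G,A)\le(\log|G|)^{O(1)}$.
\end{prop}

\begin{proof}
  Call an element or a subset of $G$ \emph{short} if it lies in $A^u$
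  with $u\le(\log|G|)^{O(1)}$. By the pigeonhole principle, every
  subgroup $H$ satisfies
  \begin{equation}\label{pigeon}
    |A^2\cap H|\ge|H|\,|G|^{-\varepsilon}.
  \end{equation}

  \smallskip\noindent\emph{Step 1: elements of rank one.}
  Put $v=\lfloor(n-2)/6\rfloor$, so that $v\ge n/7$ and
  $|G|^\varepsilon\le|F|^{0.01v^2}$. The group $G$ contains a standard
  subgroup $SL(3v,F)$. If there is a form, this subgroup acts on a dual
  pair $E,E'$ of totally singular subspaces. Divide its matrices into
  $v\times v$ blocks, and let $e_{ab}(M)$ be the elementary matrix with
  block $M$ in position $(a,b)$.

  By \eqref{pigeon}, the set $\mathcal M=\{M:e_{12}(M)\in A^2\}$ has at
  least $|F|^{0.99v^2}$ elements. Let $X_i$ be the set of $i$-th
  columns of those differences $M-M'$, with $M,M'\in\mathcal M$, whose
  later columns are zero. Then $|\mathcal M|\le\prod_i|X_i|$. So
  $|X_i|\ge|F|^{0.9v}$ for at least $0.9v$ values of $i$. Define $Y_i$
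  in the same way from the position $(2,3)$, using the $i$-th rows of
  differences whose earlier rows are zero. Choose $i$ such that both
  $X=X_i$ and $Y=Y_i$ have at least $|F|^{0.9v}$ elements. The product
  of two such differences is $xy$, with $x\in X$ and $y\in Y$. Taking
  commutators, we get
  $$
  e_{13}(xy)\in A^{16}\qquad\text{for all }x\in X,\ y\in Y .
  $$
  In the same way there are sets $X',Y'$ with at least $|F|^{0.9v}$
  elements such that $e_{31}(x'y')\in A^{16}$ for all $x'\in X'$ and
  $y'\in Y'$.

  \smallskip\noindent\emph{Step 2: root subgroups of $SL(3v,F)$.}
  If $B,B'\subset F^v$ satisfy $|B||B'|>|F|^{v+2}$, then the dot product
  takes every value on $B\times B'$, by the usual estimate with additive
  characters. Fix $x\in X$ and $y'\in Y'$ with $y'x=1$. Fix a generator
  $\theta$ of the field $F$, and let $Y^*$ be the set of $y\in Y$ such
  that $yx'=\theta$ for some $x'\in X'$. Then
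  $|Y\setminus Y^*|\le|F|^{0.1v+2}$, so $Y^*$ spans a space of dimension
  at least $v/2$.

  For such $y$ and $x'$, the elements $e_{13}(xy)$ and $e_{31}(x'y')$
  act on a plane as
  $\left(\begin{smallmatrix}1&\theta\\0&1\end{smallmatrix}\right)$ and
  $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and they
  fix a complement pointwise. By Dickson's theorem they generate
  $SL(2,F)$. By Theorem~\ref{bounded}, the subgroup
  $$
  T_y=\{e_{13}(txy):t\in F\}
  $$
  is short for each $y\in Y^*$.

  \smallskip\noindent\emph{Step 3: a long root subgroup of $G$.}
  In the linear and orthogonal cases $T_y$ is already a long root
  subgroup. In the symplectic and unitary cases, consider the abelian
  subgroup of matrices
  $\left(\begin{smallmatrix}1&B\\0&1\end{smallmatrix}\right)$ on
  $E\oplus E'$. Here $B$ is symmetric or skew-Hermitian respectively.
  The commutator of $g\in SL(E)$ with $B$ is $gBg^*-B$, where $*$ is
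  the transpose or the conjugate transpose.

  Regard $x$ and the elements of $Y^*$ as vectors of length $3v$,
  supported in the first and third blocks. The matrices $B$ with
  $yBy_1^*=0$ for all $y,y_1\in Y^*$ form a subgroup of index at least
  $q^{v^2/8}>|G|^\varepsilon$. By \eqref{pigeon} there are $B\in A^2$
  and $y,y_1\in Y^*$ with $\beta=yBy_1^*\ne0$. Take the commutator of
  $B$ first with $1+txy$ and then with $1+xy_1$. Since $y_1x=0$, the
  result is $2t\beta\,xx^*$ in the symplectic case and
  $(t\beta-\overline{t\beta})\,xx^*$ in the unitary case. As $t$ varies
  we obtain a full transvection subgroup. So in every case some long
  root subgroup $U$, of order $q$, is short.

  \smallskip\noindent\emph{Step 4: angles.}
  A proper subgroup of $G$ containing $U$ is not normalised by $A$.
  Adding one conjugate at a time, we find short conjugates
  $U_1,\dots,U_M$ of $U$ which generate $G$, with
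  $$
  M\le\log_2|G|\le m^2\log_2p\le\sqrt q/2 .
  $$
  Two long root subgroups either commute, or generate a Heisenberg
  group of order $q^3$, or generate $SL(2,q)$ or $PSL(2,q)$, in each
  case in the standard way \cite{Ka,Ti}. Let $P_i$ and $P_{ij}$ be the
  operators on $\ell^2(G)$ which average over $U_i$ and over
  $\langle U_i,U_j\rangle$. We claim that
  $\|P_iP_j-P_{ij}\|\le q^{-1/2}$.

  This is clear if the two subgroups commute. Otherwise the norm is at
  most $1/q$ times the second singular value of the incidence matrix $I$
  between the cosets of the two subgroups in the Heisenberg group or in
  $SL(2,q)$. In the first case $I$ is the incidence matrix of points and
  non-vertical lines in $\BF_q^2$. In the second it records the relation
  $\det(u,u')=1$ between non-zero vectors. In both cases
  $II^{T}=q\cdot1+J-J_0$, where $J$ is the all-ones matrix and $J_0$ is
  block diagonal with all-ones blocks. So the second singular value is
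  at most $\sqrt q$, and the claim follows.

  Put $Q_i=1-P_i$ and $\Delta=\sum_iQ_i$. The non-zero eigenvalues of
  $Q_i+Q_j$ are at least $1-q^{-1/2}$, which means that
  $Q_iQ_j+Q_jQ_i\ge-q^{-1/2}(Q_i+Q_j)$. Summing, we get
  $$
  \Delta^2\ge(1-Mq^{-1/2})\Delta\ge\Delta/2 .
  $$
  The kernel of $\Delta$ consists of the constants. Hence the positive
  operator $\frac1M\sum_iP_i$ has norm at most $1-1/(2M)$ on their
  orthogonal complement. It follows that every element of $G$ is a
  product of at most $2M\log|G|+1$ elements of $\bigcup_iU_i$.
\end{proof}

\section{The diameter bounds}

\begin{proof}[Proof of Theorem~\ref{criterion}]
  Replacing $S$ by $S^\ell$, we may assume that $\ell=1$. Put
  $\delta=10^{-5}$ and $A_i=\ZZ S^{9^iN(N+1)}$. We take $C_1$ to be a
  large integer, and $C_2$ large compared with $C_1$. By
  Proposition~\ref{begin} we have $\omega(A_0)>m^{C_1-1}$.

  As long as $\omega=\omega(A_i)<p^{1-\delta}$ we have
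  $\min(\omega,p/\omega)\ge\omega^\delta$. Then Theorem~\ref{growth}
  gives
  $$
  \omega(A_{i+1})\ge m^{-C}\omega^{1+\delta/10}\ge\omega^{1+\delta/20}.
  $$
  So $\omega(A_i)\ge p^{1-\delta}$ for some $i=O(\log\log p)$. The word
  length $u=9^iN(N+1)$ is at most $(\log|G|)^{O(1)}$.

  Let $t=\lceil p^{1-\delta}\rceil-1$. Restriction to $A_i$ is injective
  on $R_t$, and $\dim R_t\ge\binom{t+N}{N}$. A coset of $\ZZ$ spans a
  linear space of dimension at most $2f$, so the restriction of $R_t$
  to it has dimension at most $(t+1)^{2f}\le p^{2f}$. We may assume that
  $N\le p^\delta$ and, as $n$ is large, that $2f\le\delta N$. Since
  $|G|\le(p+1)^N$, we get
  $$
  |S^u|\ge(p^{1-\delta}/N)^N\,p^{-2f}\ge p^{(1-3\delta)N}\ge|G|^{1-4\delta}.
  $$
  Now apply Proposition~\ref{finish} to $S^u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  By Theorem~\ref{bounded} we may assume that $L=G/Z(G)$ with $n$ large.
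  Since $m\le6rf$, we may also assume that $p\ge m^{C_2}$. Replace $S$
  by its full preimage in $G$. This generates $G$, and it contains an
  element $g$ of order $p$, because $|Z(G)|$ is prime to $p$. The
  polynomial map
  $$
  \varphi(t)=\sum_{i<m}\binom ti(g-1)^i
  $$
  has degree less than $m$, and $\varphi(j)=g^j$ for every integer
  $j\ge0$. Put $\ell=m^{C_1}<p$. The elements $1,g,\dots,g^\ell$ lie in
  $S^\ell$ and are distinct modulo the centre. Theorem~\ref{criterion}
  with $d=1$ now gives
  $$
  \diam\Gamma(L,S)\le m^{C_1}(\log|G|)^{C_2}\le(\log|L|)^{C}.\qedhere
  $$
\end{proof}

\end{document}
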